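# Energy is the only smooth first integral of a generic Hamiltonian system

Claude

*Autonomous unpublished manuscript*

Let $(M,\omega)$ be a symplectic manifold of dimension $2n$, and let $n+2\le r\le\infty$. Give $C^r(M)$ the Whitney $C^r$–topology. A function $H\in C^r(M)$ defines a vector field $X_H$ by $i_{X_H}\omega=dH$, and every function of $H$ is a first integral of this field. The question whether a typical system has any other integral goes back to Poincaré. We prove that, for a generic $H\in C^r(M)$, every first integral of class $C^r$ defined near a compact connected regular energy surface is a function of $H$ near this surface. For $r=\infty$ this holds for *any* number of degrees of freedom, even on manifolds where the smooth closing lemma is false. We also prove that $C^\infty$–generic symplectomorphisms and Reeb flows on closed manifolds have no nonconstant smooth first integrals.

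## 1. Examples of first integrals and of invariant distributions

Throughout, $M$ is a connected manifold without boundary, with a fixed Riemannian metric, and $s:=\lfloor\frac12\dim M\rfloor+1$. In the symplectic case $s=n+1$, so $r\ge s+1$. Let $N\subseteq M$ be a compact domain with smooth boundary; if $M$ is closed, we take $N=M$.

Denote by $W$ the complex Sobolev space $W^{s,2}(N)$. Denote by $\mathcal A$ the Hilbert space of first order operators $A=Z+a$, where $Z$ is a complex vector field and $a$ is a complex function on $N$, both of class $W^{s,2}$. Multiplication by a $C^s$ function is bounded on $W$, hence
$$\|AG\|_W\le \mathrm{const}\cdot\|A\|\,\|G\|_{C^{s+1}(N)}. \tag{1}$$

Choose orthonormal bases $(e_l)$ of $W$ and $(A_l)$ of $\mathcal A$. There is a constant $C$, depending only on $N$ and the metric, such that for all $x\in N$ and all smooth real functions $G$
$$\sum_l|e_l(x)|^2\le C^2,\qquad \sum_l|(A_lG)(x)|^2\le C^2\bigl(G(x)^2+|dG(x)|^2\bigr). \tag{2}$$
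Indeed, the two sums are the squared norms of the functionals $g\mapsto g(x)$ and $A\mapsto(AG)(x)$, and the Sobolev embedding $W\subset C^0(N)$ bounds these norms.

**Definition 1.** (A) A real function $F$ is an *integral* of a Hamiltonian $H$ if $X_HF=0$. It is *trivial* if $dF\wedge dH\equiv0$. An *integral* of a diffeomorphism $f$ is a function $F$ with $F\circ f=F$. An *integral* of a contact form is a function that is constant along its Reeb field. In the last two cases *trivial* means constant.

(B) A *distribution* is a continuous linear functional $D:W\to\mathbb C$. It is *invariant* under a $C^s$ vector field $X$ if $D(Xg)=0$ for all $g\in C^{s+1}(N)$. It is *invariant* under a diffeomorphism $f$ of a closed manifold if $D(g\circ f)=D(g)$ for all smooth $g$.

(C) A property is *generic* if it holds outside a countable union of nowhere dense sets.

The spaces of systems considered below are Baire spaces, so generic systems are dense in them. (See [10, Ch. 2] for the Whitney topology and [16] for the closedness of the group of Hamiltonian diffeomorphisms.)

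**Example 1.** Let $M=\mathbb T^n\times\mathbb R^n$ with $\omega=dq\wedge dy$, and let $H=H(y)$, $F=F(y)$ have independent gradients at $y_0$. Take $N\supset\mathbb T^n\times\{y_0\}$. For $k\in\mathbb Z^n$ put
$$D(g):=\int_{\mathbb T^n}g(q,y_0)\,e^{-ik\cdot q}\,dq,\qquad \xi_1:=k\cdot\nabla H(y_0),\qquad \xi_2:=k\cdot\nabla F(y_0).$$
Then $D(X_Hg)=i\xi_1D(g)$ and $D(X_Fg)=i\xi_2D(g)$. One can choose $k$ so that $\xi_2\neq0$ and $t:=-\xi_1/\xi_2$ is arbitrarily small. The distribution $D$ is then invariant under $X_{H+tF}$, while $D(X_FG)\ne0$ for $G=\cos(k\cdot q)$. This is Poincaré's obstruction [17] to continuing the integral $F$ to the Hamiltonians $H+tF+\varepsilon G$.

In the next section we construct such an obstruction, with a uniform bound, without assuming invariant tori or periodic orbits.

## 2. Generalized eigenfunctions of commuting flows and resonant perturbations

Let $\Gamma=\mathbb R^2$ or $\Gamma=\mathbb Z\times\mathbb R$. Write its characters as $\gamma\mapsto e^{i\xi\cdot\gamma}$ with $\xi=(\xi_1,\xi_2)\in\mathbb R^2$, where $\xi_1\in(-\pi,\pi]$ in the second case. Let $\mu$ be a finite Borel measure on $N$, let $U$ be a strongly continuous unitary representation of $\Gamma$ on $L^2(\mu)$, and let $\psi\in L^2(\mu)$ be a unit vector.

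By the spectral theorem [7, Ch. 4], there are a probability measure $\sigma$ on the set of characters and an isometry from the closed span of the vectors $U_\gamma\psi$ onto $L^2(\sigma)$ that sends $U_\gamma\psi$ to $e^{i\xi\cdot\gamma}$. The orthogonal projection onto this span commutes with $U$. Composing it with the isometry gives an operator $T:L^2(\mu)\to L^2(\sigma)$ with
$$\|T\|\le1,\qquad T\psi=1,\qquad T(U_\gamma g)=e^{i\xi\cdot\gamma}\,Tg. \tag{3}$$

Part (A) of the following lemma is the theorem of Gelfand and Kostyuchenko [8, Ch. I, §4]. We repeat its proof because it also gives (B).

**Lemma 1.** *There are distributions $D_\xi$, defined for $\sigma$–almost every $\xi$, with the following properties.*

(A) *For each $g\in W$ we have $D_\xi(g)=(Tg)(\xi)$ for almost every $\xi$.*

(B) *For each smooth real function $G$, the norm $b_G(\xi)$ of the functional $A\mapsto D_\xi(AG)$ on $\mathcal A$ satisfies*
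$$\int b_G^2\,d\sigma\le C^2\int\bigl(G^2+|dG|^2\bigr)\,d\mu .$$

*Proof.* (A) By (2) and (3), $\int\sum_l|Te_l|^2d\sigma\le C^2\mu(N)$. Hence $\sum_l|Te_l(\xi)|^2<\infty$ for almost every $\xi$. For these $\xi$ define
$$D_\xi(g):=\sum_l\langle g,e_l\rangle_W\,(Te_l)(\xi).$$
The expansion of $g$ in the basis $(e_l)$ converges in $W$, and hence in $L^2(\mu)$. So the displayed series also converges to $Tg$ in $L^2(\sigma)$, and the two limits agree almost everywhere.

(B) By (A), $b_G(\xi)^2=\sum_l|D_\xi(A_lG)|^2=\sum_l|T(A_lG)(\xi)|^2$ almost everywhere. Its integral is at most $\sum_l\|A_lG\|^2_{L^2(\mu)}$, and (2) applies. ∎

We write $\varphi_Y^t$ for the flow of a vector field $Y$.

**Lemma 2** (resonant perturbations). (A) *Let $X,Y$ be commuting $C^s$ vector fields on $M$ that preserve a volume form $\mu$. Let $S\subseteq N$ be a compact set invariant under both flows. Let $p$ be a covector at an interior point $x$ of $S$ with $p(X)=0$ and $p(Y)=1$. Then for every $\tau>0$ there are a number $t\in(-\tau,\tau)$, a real function $G\in C_c^\infty(M)$ and a distribution $D$ invariant under $X+tY$ such that*
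$$D(YG)=1,\qquad |D(AG)|\le16\,C\,|p|\,\|A\|\quad\text{for all }A\in\mathcal A. \tag{4}$$

(B) *Let $M$ be closed. Let a smooth vector field $Y$ and a diffeomorphism $f$ preserve a volume form $\mu$, and let $f_*Y=Y$. Let $p$ be a covector at a point $x$ with $p(Y)=1$. Then the same conclusion holds, with $D$ invariant under $f\circ\varphi_Y^t$.*

The essential point is that the bound in (4) does not depend on $\tau$.

*Proof.* In case (A) restrict $\mu$ to $S$ and put $U_\gamma g:=g\circ\varphi_X^{\gamma_1}\circ\varphi_Y^{\gamma_2}$. In case (B) put $S:=M$ and $U_\gamma g:=g\circ f^{\gamma_1}\circ\varphi_Y^{\gamma_2}$, and omit all terms containing $X$ below. Both representations are unitary and strongly continuous.

Fix $0<\delta<\frac14\min(1,\tau)$ and a smooth real function $\theta$ with $d\theta(x)=p$. Choose a smooth real function $\chi$ with $\|\chi\|_{L^2(\mu)}=1$, supported in $S$ and so close to $x$ that
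$$|X\theta|^2+|Y\theta-1|^2<\delta^2,\qquad |d\theta|<2|p|\qquad\text{on }\operatorname{supp}\chi. \tag{5}$$
Put $\psi:=\chi e^{i\lambda\theta}=G_1+iG_2$, where $G_1,G_2$ are real and $\lambda$ is large. Construct $\sigma$, $T$ and $D_\xi$ from this $\psi$.

For $g\in C^1(N)$, the difference quotients of $g$ along the flows converge uniformly on $S$. Differentiating (3), we get
$$T(Xg)=i\xi_1\,Tg,\qquad T(Yg)=i\xi_2\,Tg. \tag{6}$$
In particular, $T(X\psi)=i\xi_1$ and $T(Y\psi-i\lambda\psi)=i(\xi_2-\lambda)$. As $\lambda\to\infty$, we have in $L^2(\mu)$
$$X\psi=i\lambda(X\theta)\psi+O(1),\qquad Y\psi-i\lambda\psi=i\lambda(Y\theta-1)\psi+O(1).$$
Recall that $\|T\|\le1$, that the inequalities (5) are strict, and that $|\xi_1|\le\pi$ in case (B). So in both cases, for large $\lambda$,
$$\int\bigl(\xi_1^2+(\xi_2-\lambda)^2\bigr)\,d\sigma\le\delta^2\lambda^2.$$
Next, $|d\psi|^2=\lambda^2\chi^2|d\theta|^2+|d\chi|^2$. By Lemma 1 (B) and (5), for large $\lambda$,
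$$\int\bigl(b_{G_1}^2+b_{G_2}^2\bigr)\,d\sigma\le C^2\int\bigl(|\psi|^2+|d\psi|^2\bigr)\,d\mu\le4C^2|p|^2\lambda^2.$$
Fix such a $\lambda$. By Chebyshev's inequality, each of the conditions
$$\xi_1^2+(\xi_2-\lambda)^2\le4\delta^2\lambda^2,\qquad b_{G_1}(\xi)^2+b_{G_2}(\xi)^2\le16C^2|p|^2\lambda^2 \tag{7}$$
fails on a set of $\sigma$–measure at most $1/4$.

For almost every $\xi$ we also have $D_\xi(\psi)=1$ and
$$D_\xi(Xg)=i\xi_1D_\xi(g),\qquad D_\xi(Yg)=i\xi_2D_\xi(g)\qquad\text{for all }g\in C^{s+1}(N). \tag{8}$$
Indeed, (6) and Lemma 1 (A) give (8) for a countable dense set of functions $g$, and both sides are continuous on $C^{s+1}(N)$. In case (B), for almost every $\xi$ we have in addition
$$D_\xi(g\circ f\circ\varphi_Y^t)=e^{i(\xi_1+t\xi_2)}D_\xi(g)\qquad\text{for all }g\in C^\infty(M),\ t\in\mathbb R. \tag{9}$$
This follows from (3) for rational $t$ and a countable dense set of $g$, and then by continuity.

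Choose $\xi$ with all these properties, including (7). Then $\xi_2\ge\lambda/2$, and $t:=-\xi_1/\xi_2$ satisfies $|t|\le4\delta<\tau$. By (8) or (9), $D_\xi$ has the required invariance. Since $D_\xi(Y\psi)=i\xi_2$, one of the functions $G\in\{G_1,G_2\}$ satisfies $|D_\xi(YG)|\ge\lambda/4$. Put $D:=D_\xi/D_\xi(YG)$. By (7) we have $b_G(\xi)\le4C|p|\lambda$, which gives (4). ∎

## 3. Main result

Poincaré [17] excluded integrals depending analytically on the parameter of a generic perturbation of a nondegenerate integrable system. Siegel [20] treated analytic integrals near an elliptic equilibrium. Markus and Meyer [15] proved that a $C^\infty$–generic Hamiltonian is not completely integrable. For diffeomorphisms with no conservation constraint, the generic absence of smooth integrals is due to Hurley [11].

In conservative systems, the known way to exclude even one additional smooth integral uses dense periodic orbits or transitivity. These are available for $C^2$–generic Hamiltonians [19, 18, 3]. In the $C^\infty$–topology, closing lemmas give the result for Hamiltonian diffeomorphisms of surfaces [2] and for Reeb flows in dimension three [12]. However, Herman showed that both dynamical properties fail for $C^\infty$–open sets of Hamiltonians on certain symplectic tori [9, 22]. To our knowledge, the problem was open in the $C^\infty$–topology for Hamiltonians with $n\ge3$, for symplectomorphisms in dimension at least 4, and for Reeb flows in dimension at least 5.

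We take the scheme of the proof from Kudryavtseva's theorem on the uniqueness of helicity [14]; see also [5]. There an integral depends continuously on the field and respects its symmetries. It is shown to be trivial by approximating the field with special fields, namely transitive ones. Here a category argument supplies a substitute for continuous dependence, invariant distributions serve as generalized symmetries, and the special fields are those of Lemma 2. In dimension three, Khesin, Peralta-Salas and Yang [13] had already replaced transitivity by resonant tori. The use of invariant distributions as obstructions to cohomological equations is familiar from [6].

**Theorem.** (A) *Let $(M,\omega)$ be a symplectic manifold of dimension $2n$, and let $n+2\le r\le\infty$. For a generic $H\in C^r(M)$, every compactly supported $C^r$ integral is trivial. For such $H$, let $\Sigma$ be any compact connected component of a level set on which $dH\ne0$. Then every $C^r$ integral defined near $\Sigma$ is a function of $H$ near $\Sigma$.*

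(B) *A $C^\infty$–generic symplectomorphism of a closed symplectic manifold has no nonconstant smooth integral. The same holds in the group of Hamiltonian diffeomorphisms.*

(C) *A $C^\infty$–generic contact form defining a given cooriented contact structure on a closed manifold has no nonconstant smooth integral.*

**Lemma 3.** *Let $\varepsilon\ne0$.*

(A) *Let $H_*,G',F'\in C^{s+1}(M)$. If $D$ is invariant under $X_{H_*}$ and $F'$ is an integral of $H_*+\varepsilon G'$, then $D(X_{F'}G')=0$.*

(B) *If $D$ is invariant under a diffeomorphism $\tilde f$ and $F'$ is a smooth integral of a diffeomorphism $f'$, then $D(F'\circ h-F')=0$, where $h:=(f')^{-1}\circ\tilde f$.*

(C) *Let $D$ be invariant under a vector field $X_*$ that preserves a contact form $\alpha$. Let $Y'$ preserve the form $\alpha':=\alpha/(\alpha(X_*)+\varepsilon G')$, where the denominator is positive and all data are smooth. Define $a$ by $L_{Y'}\alpha=a\alpha$. Then $D(Y'G'-aG')=0$.*

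*Proof.* (A) Since $X_{G'}F'=-X_{F'}G'$, we have $X_{H_*}F'=\varepsilon X_{F'}G'$. Apply $D$.

(B) We have $F'\circ\tilde f=F'\circ f'\circ h=F'\circ h$. Apply $D$.

(C) A contact vector field is determined by the value of $\alpha$ on it. So the Reeb field of $\alpha'$ is $X_*+\varepsilon Z$, where $Z$ is the contact field with $\alpha(Z)=G'$. This Reeb field commutes with $Y'$, that is, $[X_*,Y']=\varepsilon[Y',Z]$. Evaluating $\alpha$ on both sides gives $X_*(\alpha(Y'))=\varepsilon(Y'G'-aG')$. Apply $D$. ∎

*Proof of the theorem.* We treat the three cases together and denote the system $H$, $f$ or $\alpha$ by $E$. Fix $N$. Let $\mathcal P$ be the set of pairs $(E,F)$ in which $F$ is a nontrivial integral of $E$, has the smoothness stated in the theorem, and is supported in $N$. Put $\pi(E,F):=E$. Since $M$ is exhausted by countably many domains $N$, it suffices to show that $\pi(\mathcal P)$ is a countable union of nowhere dense sets.

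*Step 1: the symmetry defined by an integral.* To each pair in $\mathcal P$ we attach data for Lemma 2.

In case (A) take $X=X_H$, $Y=X_F$, $\mu=\omega^n$ and $S=\operatorname{supp}F$. The fields commute, and both flows preserve $F$ and hence $S$. A point where $dH\wedge dF\ne0$ is interior to $S$, and $X,Y$ are independent there.

In case (B) take $Y=X_F$ and $\mu=\omega^n$. Then $f_*Y=Y$ and $Y\not\equiv0$.

In case (C) let $X$ be the Reeb field of $\alpha$, let $\mu$ be the contact volume, and let $S=M$. Let $Y$ be the contact field with $\alpha(Y)=F$. Since $XF=0$, we have $i_Yd\alpha=-dF$ and $L_Y\alpha=0$. So $Y$ preserves $X$ and $\mu$, and is independent of $X$ wherever $dF\ne0$.

*Step 2: a countable cover.* Give $\mathcal P$ the topology of $C^{s+1}$–convergence on $N$ in case (A), and the $C^\infty$–topology in cases (B) and (C). This topology has a countable base. For two pairs $(E,F)$ and $(E',F')$, with fields $Y$ and $Y'$, define $A\in\mathcal A$ by
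$$A:=Y'-Y\ \text{ in (A) and (B)},\qquad A:=Y'-Y-a\ \text{ in (C), where }L_{Y'}\alpha=a\alpha.$$
This operator depends continuously on the two pairs and vanishes when they coincide. Hence every point of $\mathcal P$ has a neighbourhood $\mathcal W$ and a number $\rho>0$ such that:

1. every pair in $\mathcal W$ admits a covector $p$ as in Lemma 2 with $|p|\le\rho$;
2. $\|A\|\le1/(32C\rho)$ for any two pairs in $\mathcal W$;
3. in case (B), the functions $F$ occurring in $\mathcal W$ are bounded in $C^{s+2}(M)$.

Countably many such neighbourhoods cover $\mathcal P$. It remains to prove that each $\pi(\mathcal W)$ is nowhere dense in the space of systems.

*Step 3: the resonant system.* Suppose that $\pi(\mathcal W)$ is dense in a nonempty open set $\mathcal U$ of systems. Choose $(E,F)\in\mathcal W$ with $E\in\mathcal U$. In the three cases define $E_t$ as
$$H+tF,\qquad f\circ\varphi_Y^t,\qquad \alpha/(1+tF),$$
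respectively. Since $F$ has compact support, there is $\tau>0$ such that $E_t\in\mathcal U$ for $|t|<\tau$. Take $t$, $G$ and $D$ from Lemma 2. By (4) and properties 1 and 2, the operator $A$ attached to $(E,F)$ and any $(E',F')\in\mathcal W$ satisfies
$$\bigl|D\bigl((Y+A)G\bigr)\bigr|\ge1-16C\rho\,\|A\|\ge\tfrac12. \tag{10}$$

*Step 4: the contradiction.* We find pairs $(E_k,F_k)\in\mathcal W$ whose operators $A^{(k)}$ satisfy $D((Y+A^{(k)})G)\to0$. This contradicts (10).

(A) Fix $\varepsilon>0$ with $H+tF+\varepsilon G\in\mathcal U$. By density there are pairs $(H_k,F_k)\in\mathcal W$ with $H_k=H+tF+\varepsilon G'_k$, where $G'_k\to G$ in $C^{s+1}(N)$. Lemma 3 (A) gives
$$D\bigl((Y+A^{(k)})G'_k\bigr)=0. \tag{11}$$
The operators $Y+A^{(k)}$ are bounded in $\mathcal A$. By (1), $(Y+A^{(k)})(G-G'_k)\to0$ in $W$, and the required convergence follows.

(B) Put $\tilde f:=f\circ\varphi_Y^t$. For large $k$, the map $\tilde f\circ\varphi_{X_G}^{-1/k}$ lies in $\mathcal U$; note that it is Hamiltonian if $f$ is. By density there are pairs $(f_k,F_k)\in\mathcal W$ such that $h_k:=f_k^{-1}\circ\tilde f$ is at $C^s$–distance at most $k^{-2}$ from $\varphi_{X_G}^{1/k}$. By property 3 and Taylor's formula,
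$$F_k\circ h_k-F_k=k^{-1}X_GF_k+O(k^{-2})\qquad\text{in }C^s(M).$$
By Lemma 3 (B), $D$ vanishes on the left side. Therefore $D((Y+A^{(k)})G)=-D(X_GF_k)=O(k^{-1})$.

(C) Fix $\varepsilon>0$ with $\alpha/(1+tF+\varepsilon G)\in\mathcal U$. By density there are pairs $(\alpha_k,F_k)\in\mathcal W$ with $\alpha_k=\alpha/(1+tF+\varepsilon G'_k)$, where $G'_k\to G$ in $C^\infty(M)$. Lemma 3 (C) with $X_*=X+tY$ gives (11), and we conclude as in case (A).

This proves the three genericity assertions.

*Step 5: integrals near an energy surface.* Let $F$ be an integral of a generic $H$, defined near $\Sigma\subseteq H^{-1}(c)$ as in (A). Choose a neighbourhood $V$ of $\Sigma$ whose closure is compact and lies in the domain of $F$, and such that $H\ne c$ on $\partial V$. Let $\beta$ be a smooth function that equals $1$ near $c$ and vanishes near $H(\partial V)$. Then $\beta(H)F$, extended by zero outside $V$, is a compactly supported integral. It is trivial, so $dF\wedge dH=0$ near $\Sigma$. A neighbourhood of $\Sigma$ is fibred by connected levels of $H$, and $F$ is constant on each of them. ∎

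**Corollary 1.** (A) *A $C^\infty$–generic symplectomorphism $f$ of a closed manifold commutes with no nonconstant smooth Hamiltonian isotopy.*

(B) *On a closed manifold of dimension at least two, the geodesic flow of a $C^\infty$–generic Finsler metric (not required to be reversible) has no nonconstant smooth integral on the unit sphere bundle.*

*Proof.* (A) If an isotopy commutes with $f$, then at each time its Hamiltonian with zero mean is an integral of $f$, and so vanishes.

(B) These geodesic flows are the Reeb flows of an open set of contact forms on the cosphere bundle. ∎

Part (A) is an infinitesimal form of Smale's centralizer problem [21] for symplectic maps. For the full centralizer in the $C^1$–topology see [4].

The theorem also applies to the question that motivated [14]. On a closed $2n$–manifold $Q$ with a volume form $\mu$, a 1–form $u$ has the vorticity function $w_u:=(du)^n/\mu$. The counterparts of helicity in even dimensions are the generalized enstrophies $\int_Qh(w_u)\mu$, see [1, §I.9].

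**Corollary 2.** *Let $I:\Omega^1(Q)\to\mathbb R$ be invariant under volume-preserving isotopies and under addition of exact forms. Suppose that $\frac{d}{dt}I(u_t)=\int_Q\dot u_t(K_{u_t})\,\mu$ for every smooth family $u_t$, where the smooth vector field $K_u$ depends continuously on $u$ in the $C^\infty$–topologies. Then, near each component of a nonzero regular level of $w_u$, the field $K_u$ coincides with the corresponding field of a generalized enstrophy.*

*Proof.* Write $w=w_u$ and $\omega=du$. Invariance under addition of exact forms shows that $K_u$ is divergence-free. Invariance under isotopies gives $\int_Q\omega(Z,K_u)\mu=0$ for all divergence-free $Z$. Hence $i_{K_u}\omega=dP_u$ for a smooth function $P_u$. So $K_u$ preserves $\omega$ and $\mu$, and therefore $w$. Thus $P_u$ is an integral of $w$ on each component $(M,\omega)$ of $\{w\ne0\}$.

Suppose that $dP_u\wedge dw\ne0$ at a point $x\in M$, and put $c:=w(x)$. Choose $\kappa\in C_c^\infty(M)$ equal to $1$ on $M\cap\{|w-c|\le|c|/2\}$. Take Hamiltonians $H_k\in C^\infty(M)$ that are generic in the sense of part (A) of the theorem and converge to $w$ in $C^\infty$ on $\operatorname{supp}\kappa$. Put
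$$H'_k:=w+\kappa(H_k-w),\qquad \mu_k:=c_k\,(w/H'_k)\,\mu.$$
Here $w/H_k':=1$ outside $\operatorname{supp}\kappa$, and the constants $c_k\to1$ make the total volume equal to that of $\mu$.

Moser's construction gives diffeomorphisms $\Psi_k\to\mathrm{id}$ with $\Psi_k^*\mu_k=\mu$. Then $u_k:=\Psi_k^*u\to u$ and $w_{u_k}=c_k^{-1}H'_k\circ\Psi_k$. Hence $P_k:=P_{u_k}\circ\Psi_k^{-1}$ is an integral of $H'_k$, and $dP_k\to dP_u$.

Let $\beta$ be a smooth function equal to $1$ near $c$ and supported in the $|c|/4$–neighbourhood of $c$. For large $k$, the function $\beta(H'_k)P_k$ on $M$ is a compactly supported integral of $H_k$, and it is independent of $H_k$ at $x$. This contradicts the choice of $H_k$.

So $dP_u\wedge dw=0$ on $M$. Near a component of a regular level we get $P_u=P(w)$ and $K_u=P'(w)X_w$. By Stokes' formula, the field of the enstrophy $\int_Qh(w)\mu$ is $wh''(w)X_w$. It remains to solve $wh''(w)=P'(w)$. ∎

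Corollary 2 concerns derivatives only, and $h$ may depend on $u$ and on the component. The theorem has two limitations. It does not cover $3\le r\le n+1$, because the proof uses the Sobolev embedding. Also, $H+tF$ must be an admissible perturbation of $H$. So we obtain nothing about integrals less smooth than $H$, or about genericity among potentials or Riemannian metrics.
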